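\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem}{Problem}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\Prob}{Prob}
\newcommand\F{\mathbf F}
\newcommand\hyp{\mathbf H}
\newcommand\from{\colon}

\title{Homology and random apartments in coarse rigidity\\ of non-affine buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a rigidity theorem for thick, regular, locally finite buildings whose Weyl group is irreducible and non-affine and has a pseudomanifold as its nerve. The buildings need not be Gromov hyperbolic and need not have any automorphisms. Every quasi-isometry between two of them is a bounded distance from an isomorphism. More generally, a coarse embedding between two of them of equal dimension cannot raise a certain critical exponent, and it preserves the exponent only if it is a bounded distance from an isomorphism. The proof applies the top dimensional homology method of Mosher and Whyte to a random apartment.
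\end{abstract}

Kleiner and Leeb showed that an irreducible Euclidean building of higher rank can be reconstructed from its large scale geometry. A typical Weyl group, however, is neither affine nor word hyperbolic. Its buildings contain flats, but the apartments are not flat, and there is no Gromov boundary on which to do analysis. We treat a large class of such buildings with the homological method that Mosher and Whyte used for mapping class groups \cite{Mosher}. The method gives rigidity for coarse embeddings as well as for quasi-isometries.

Let $(W,S)$ be a Coxeter system with $S$ finite. Its \emph{nerve} $L$ is the complex of subsets of $S$ that generate finite groups. Call $(W,S)$ \emph{admissible of dimension $n\ge 2$} if it is irreducible and non-affine, and $L$ is a closed $(n-1)$-dimensional pseudomanifold. The last condition means that each simplex lies in an $(n-1)$-simplex, each $(n-2)$-simplex lies in exactly two, and any two $(n-1)$-simplices are joined by a gallery.

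A building $\Delta$ of this type is \emph{admissible} if for each $\sigma\in S$ all $\sigma$-panels have the same number $q_\sigma+1$ of chambers, with $2\le q_\sigma<\infty$. Let $q_w$ be the product of the $q_\sigma$ along a reduced word for $w$, and put
$$Z(s)=\sum_{w\in W}q_w^{\,1-s},\qquad p(\Delta)=\inf\{s\mid Z(s)<\infty\}.$$
If all $q_\sigma$ equal $q$ and $W$ has growth exponent $h$, then $p(\Delta)=1+h/\log q$.

\begin{theorem}\label{Main}
Let $\Delta,\Delta'$ be admissible buildings.
\begin{enumerate}
\item Every quasi-isometry $\Delta\to\Delta'$ is a bounded distance from a unique isomorphism.
\item If $\Delta,\Delta'$ have the same dimension and $f\from\Delta\to\Delta'$ is a coarse embedding, then $p(\Delta')\le p(\Delta)$. Equality holds if and only if $f$ is a bounded distance from an isomorphism.
\end{enumerate}
In particular, every coarse embedding of $\Delta$ into itself is a bounded distance from an automorphism.
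\end{theorem}

A version of part 1 with uniform constants is given in Theorem~\ref{Quant}.

The theorem applies to the buildings of split Kac--Moody groups over finite fields with admissible Weyl group. It also applies to graph products, because a graph product of finite groups, generated by the union of its vertex groups, is the set of chambers of a right-angled building that depends only on the graph and the orders of the groups \cite[Chapter 18]{Davis}.

\begin{corollary}
Consider graph products of finite groups of order at least $3$, over $1$-skeleta of closed flag pseudomanifolds of positive dimension that are not joins. Two such groups are quasi-isometric if and only if their graphs, labelled by the orders of the vertex groups, are isomorphic. Every coarse embedding of such a group into itself is a quasi-isometry.
\end{corollary}

For instance, one may use the barycentric subdivision of any closed connected triangulated manifold of dimension at least $2$. None of the resulting groups is word hyperbolic. With vertex groups $(\mathbf Z/2)^2$ they are right-angled Coxeter groups.

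Part 1 of Theorem~\ref{Main} settles, for admissible buildings, a problem from the list of Farb, Hruska and Thomas \cite{FHT}:

\begin{problem}
Determine the quasi-isometries of a nonpositively curved polyhedral complex, such as a non-affine building, and the groups quasi-isometric to it.
\end{problem}

Some hypotheses are needed. Trees, products with a tree factor, and thin buildings such as tilings of $\hyp^n$ all have quasi-isometries far from any automorphism. Part 2 fails for Euclidean buildings, which all have $p=1$. We prove nothing for nerves that are not pseudomanifolds. We use that hypothesis to make an apartment carry exactly one nonzero top dimensional cycle.

\paragraph{Contents:}
\begin{enumerate}
\item Earlier results and techniques.
\item Top dimensional cycles in buildings.
\item Half-spaces in the Weyl group.
\item Random apartments, and the proof of Theorem~\ref{Main}.
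\item Quasi-isometries that do not fold.
\end{enumerate}

\section{Earlier results and techniques}

We regard a building as its set of chambers, with Weyl distance $\delta$ and gallery metric $d=\ell\circ\delta$. An \emph{isomorphism} is allowed to change types by an isomorphism of Coxeter systems. A \emph{coarse embedding} is a Lipschitz map $f$ such that $d(fx,fy)\to\infty$ uniformly as $d(x,y)\to\infty$. We write $\bar f$ for a coarse inverse and $N_r$ for closed $r$-neighborhoods. Objects attached to $\Delta'$ carry a prime.

\paragraph{Example: Euclidean buildings.} The theorem of Kleiner and Leeb \cite{KL} is proved by recognizing maximal flats in the asymptotic cone. This works because the apartments are the maximal flats.

\paragraph{Example: Fuchsian buildings.} Here the apartments are hyperbolic planes. Part 1 of Theorem~\ref{Main} is due to Bourdon and Pajot \cite{BP} in the right-angled case, and to Xie \cite{Xie} for Fuchsian buildings with cocompact lattices. Bounds and Xie \cite{BX} deduced rigidity for some right-angled Coxeter groups. These proofs use quasiconformal analysis on the Gromov boundary. Clais \cite{Clais} began such an analysis for right-angled hyperbolic buildings of dimensions 3 and 4, and asked about their rigidity. For graph products of finite groups that are not hyperbolic, Genevois \cite{Genevois} found subgroups that every quasi-isometry must respect.

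\paragraph{Example: the exponent.} When the nerve is an orientable pseudomanifold, L\'opez Neumann \cite{LN} identified $p(\Delta)$ as the critical exponent of top degree $\ell^p$-homology, which makes it a quasi-isometry invariant. The extremal cycle is the average of the apartments through a chamber; see also Dymara \cite{Dymara} and Bourdon \cite{Bourdon}. For Bourdon's right-angled Fuchsian buildings, the inequality in part 2 follows from the work of Hume, Mackay and Tessera \cite{HMT}. Our main concern is the case of equality.

\paragraph{Technique: top dimensional supports.} In a complex of dimension $n$, an $n$-dimensional homology class contains just one cycle. A quasi-isometry of uniformly contractible complexes therefore acts on the $n$-cycles themselves, with bounded error in their supports. This is Whyte's idea in \cite[Section 2]{Mosher}, where a related approach of Kleiner is also recorded. There it is used to recover the fibers of a bundle. In a building, it says that the image of an apartment is a well-defined set of chambers meeting each panel evenly. We must show that this set is again an apartment.

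\paragraph{Technique: extremality.} The image of a random apartment is a random cycle of comparable $\ell^s$ norm. Each fold in it is paid for again at all greater distances from the base chamber. Near the critical exponent, folds must therefore be rare. Away from the folds we pass to a limit map and show that it is an isomorphism. This improves the comparison of norms to an asymptotic equality, which leaves no room for even one fold. The plan of passing to limits to improve a bounded distortion to an exact one is modelled on Mostow's argument and on \cite{BP}.

Here is the uniform statement that we prove.

\begin{theorem}\label{Quant}
Let $\Delta,\Delta'$ be admissible. For all $K,C$ there is $R_1$ such that every $K,C$ quasi-isometry $\Delta\to\Delta'$ is within $R_1$ of an isomorphism. Distinct isomorphisms are at infinite distance.
\end{theorem}

\begin{corollary}
If a finitely generated group $G$ is quasi-isometric to an admissible building $\Delta$, then there is a homomorphism $G\to\Aut(\Delta)$ with finite kernel whose image is a cocompact lattice.
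\end{corollary}

\begin{proof}
The group $G$ has a proper, cobounded quasi-action on $\Delta$ with uniform constants. Replace each quasi-isometry by the automorphism within $R_1$ of it. By uniqueness the result is an action, and it is still proper and cobounded.
\end{proof}

\section{Top dimensional cycles in buildings}

\subsection{Apartments and switches}

An \emph{isometry} will mean a map that preserves $\delta$, where $\delta(u,v)=u^{-1}v$ on $W$. An \emph{apartment} is an isometric image of $W$. Each reflection has a \emph{wall}, which divides $W$ into two \emph{half-spaces} $D,D^c$. A subset of $W$ is convex if and only if it is an intersection of half-spaces. We use the following standard facts \cite[Chapter 5]{AB}.

\begin{description}
\item[(B1)] An isometry from a subset of $W$ into $\Delta$ extends to $W$.
\item[(B2)] Apartments are convex, and two isometries $W\to\Delta$ agree on a convex set. An apartment that contains $x$ and meets a panel $\pi$ contains $\proj_\pi x$, the unique chamber of $\pi$ nearest to $x$. If $\pi$ has type $\sigma$, its other chambers $y$ satisfy $\delta(x,y)=\delta(x,\proj_\pi x)\sigma$.
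\item[(B3)] Let $\iota\from E\to\Delta$ be an isometry and $c\in E$, where $E\subset W$ lies on one side of the wall between $c$ and $c\sigma$. Then $\iota$ extends by sending $c\sigma$ to any chamber other than $\iota(c)$ in the $\sigma$-panel of $\iota(c)$.
\end{description}

Let $D$ be a half-space of an apartment $A$, and let $\pi$ be a panel on its wall. By (B1) and (B3), each chamber of $\pi$ lies in an apartment $B\supset D$. A chamber of $A\setminus D$ projects to the chamber of $A\cap\pi$ outside $D$, so (B2) gives
\begin{equation}\label{Switch}
B\supset D\ \text{ and }\ A\cap\pi\ne B\cap\pi\quad\Longrightarrow\quad A\cap B=D.
\end{equation}
When $A\cap B$ is a half-space we call $B$ a \emph{switch} of $A$. Since $\Delta$ is thick, switches exist at every half-space. In particular, for $x\ne y$ there is an apartment containing $x$ but not $y$.

\subsection{Cycles and their supports}

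The Davis realization $X$ of $\Delta$ is the complex of chains of spherical residues. It is uniformly locally finite, CAT(0), and quasi-isometric to $\Delta$ \cite[Chapter 18]{Davis}. It has dimension $n$. We use possibly infinite chains with coefficients in $\F_2$, which are automatically uniformly finite.

An $n$-simplex of $X$ consists of a chamber together with a full flag of simplices of $L$. An $(n-1)$-simplex having a chamber as a vertex lies in exactly two $n$-simplices. Since $L$ is gallery connected, an $n$-cycle contains all or none of the $n$-simplices at a given chamber. Each remaining $(n-1)$-simplex begins with a panel, and lies in one $n$-simplex for each chamber of that panel. So we may make the following identification.

\paragraph{Definition:} A \emph{cycle} in $\Delta$ is a set of chambers that meets every panel in an even number of chambers.

\medskip
Every apartment is a cycle, and it contains no other nonempty cycle. The next statement adapts the proposition on supports in \cite[Section 2.2]{Mosher}.

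\begin{proposition}\label{Supports}
A coarse embedding $f\from\Delta\to\Delta'$ between admissible buildings of equal dimension induces a linear map $T=T_f$ on cycles. It depends only on the bounded distance class of $f$. There is $R$, depending only on the buildings and the coarse embedding bounds of $f$, such that:
\begin{enumerate}
\item whether $y\in Tz$ depends only on $z\cap f^{-1}N_R(y)$;
\item whether $x\in z$ depends only on $Tz\cap N_R(fx)$.
\end{enumerate}
If $f$ is a quasi-isometry, then the dimensions are automatically equal and $T_{\bar f}=T^{-1}$.
\end{proposition}

Comparing with the empty cycle, we see that $T$ is injective and that $Tz$ is within Hausdorff distance $R$ of $f(z)$.

\begin{proof}
Balls in $X'$ are contractible. By induction over skeleta there is an augmentation preserving chain map $f_\#$ that sends each simplex near $x$ to a chain uniformly near $fx$. By the same induction, two such chain maps differ by a chain homotopy with the same property. There are no $(n+1)$-simplices in $X'$, so the two maps agree on $n$-cycles. This defines $T$ and proves 1.

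The construction applies equally to maps defined on subcomplexes. Apply it to $\bar f$, defined on a bounded neighborhood of $f(\Delta)$ that carries the image of $f_\#$. Then $\bar f_\#f_\#$ is the identity on $n$-cycles, which proves 2. For a quasi-isometry, this identity shows that $X'$ has $n$-simplices, and the last assertion follows by symmetry.
\end{proof}

Two isomorphisms at bounded distance thus have the same effect on apartments, and so they are equal. This is the uniqueness assertion in Theorems~\ref{Main} and~\ref{Quant}.

\begin{lemma}\label{Near}
A nonempty cycle $z$ in a bounded neighborhood of an apartment $A$ equals $A$.
\end{lemma}

\begin{proof}
A standard retraction onto $A$ is simplicial and moves the support of $z$ a bounded distance. By the argument just given it sends $z$ to itself. So $z\subset A$.
\end{proof}

\subsection{Unfolded cycles}

Suppose a chamber $\pi^-$ has been selected in each panel $\pi$. A cycle is \emph{unfolded at $\pi$} if it misses $\pi$, or meets it in $\pi^-$ and exactly one other chamber. It is \emph{unfolded} if this holds at every panel. The selection is an \emph{orientation} if:

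\begin{description}
\item[(O1)] Every chamber lies in an unfolded apartment.
\item[(O2)] Let $A$ be an unfolded apartment meeting $\pi$, and let $D$ be the half-space of $A$ with $D\cap\pi=\{\pi^-\}$. Then every chamber of $\pi$ lies in an unfolded apartment containing $D$.
\item[(O3)] Each finite residue of rank 2 has a chamber $c_0$ such that $\pi^-=\proj_\pi c_0$ for all of its panels $\pi$.
\end{description}

The basic example is the \emph{orientation from a chamber $o$}, given by $\pi^-=\proj_\pi o$. Its unfolded apartments are those containing $o$.

The combinatorial core of the paper is the following.

\begin{theorem}\label{Unfolded}
Let $f\from\Delta\to\Delta'$ be a quasi-isometry of oriented admissible buildings. Suppose that $T$ and $T^{-1}$ take unfolded apartments to unfolded cycles. Then $f$ is within $R_1$ of an isomorphism, where $R_1$ depends only on the buildings and the quasi-isometry constants.
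\end{theorem}

We shall first use this to prove Theorem~\ref{Main}, and then prove it in Section~\ref{SectionUnfolded}.

\subsection{Limits}\label{SectionLimits}

Let $x_k$ be a sequence of chambers in $\Delta$, oriented from $o$. After passing to a subsequence, the balls $N_r(x_k)$ stabilize for each $r$, together with their Weyl distances and selected chambers. The limit $\Delta_\infty$ satisfies the building axioms, which are local, and it has the same type and parameters as $\Delta$. Subsets \emph{converge} if they eventually agree with the limit set on each ball.

\begin{lemma}\label{Limit}
Every unfolded apartment of $\Delta_\infty$ is a limit of apartments containing $o$. The limiting selection is an orientation.
\end{lemma}

\begin{proof}
Take a ball in an unfolded apartment of $\Delta_\infty$, and let $E\subset\Delta$ be its copy for large $k$. Of two $\sigma$-adjacent chambers of $E$, one is the projection of $o$ to their panel. So $\delta(o,\cdot)$ changes by $\sigma$ between them. It follows that $\delta(o,\cdot)$ is an isometry from $E\cup\{o\}$ to a subset of $W$. By (B1), $E\cup\{o\}$ lies in an apartment. This proves the first statement.

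Limits of apartments containing $o$ are unfolded. So (O1) and (O3) pass to the limit, and by the first statement so does (O2).
\end{proof}

Given a coarse embedding $f\from\Delta\to\Delta'$, we may also arrange that $(\Delta',fx_k)$, $f$ and $f_\#$ converge. We obtain a \emph{limit map} $F\from\Delta_\infty\to\Delta'_\infty$, again a coarse embedding. The limit of the $f_\#$ is a valid choice of $F_\#$. Hence $Tz_k\to T_Fz$ whenever cycles $z_k$ converge to $z$.

\section{Half-spaces in the Weyl group}

Let $(W,S)$ be admissible, with Davis complex $\Sigma$. Write $w\le u$ if $\ell(u)=\ell(w)+d(w,u)$, and let $\Cone(w)=\{u\mid w\le u\}$. This is the intersection of the half-spaces that contain $w$ but not $1$. Two walls \emph{cross} if all four intersections of their sides are nonempty. For distinct walls this happens exactly when their reflections generate a finite group.

We quote three results.
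\begin{itemize}
\item There are only finitely many sets $w^{-1}\Cone(w)$ \cite{BrinkHowlett}.
\item Families of pairwise crossing walls have bounded size \cite{NR}.
\item The group $W$ contains two independent rank one isometries of $\Sigma$ \cite[Section 4]{CF}. Hence it contains a nonabelian free group. Moreover, if $U,V$ are neighborhoods in $\overline\Sigma=\Sigma\cup\partial\Sigma$ of distinct boundary points, then $g(\overline\Sigma\setminus U)\subset V$ for some $g\in W$ \cite[Proposition 3.5 and its proof]{CF}.
\end{itemize}
Also, $\Sigma$ has no free faces because $L$ is a closed pseudomanifold. So geodesic segments extend to lines \cite[Proposition II.5.10]{BH}.

\subsection{Deep intersections}

Call a subset of $W$ \emph{deep} if it contains arbitrarily large balls. A half-space is deep: along a geodesic that enters it, the distance to the opposite half-space is convex and so tends to infinity.

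\begin{lemma}\label{Deep}
\begin{enumerate}
\item Every cone contains a half-space.
\item Let $P$ be a nonempty intersection of half-spaces with walls $H_1,\dots,H_k$, and let $W_1$ be generated by their reflections. If some wall crosses $uH_i$ for all $u\in W_1$ and all $i$, then $P$ is deep.
\item Every nonempty intersection of two half-spaces is deep.
\end{enumerate}
\end{lemma}

Part 3 is closely related to the configuration of walls found in \cite{CR}.

\begin{proof}
1. Let $V(x,y)\subset\overline\Sigma$ be the set of points whose geodesic from the center of the chamber $x$ meets the interior of the chamber $y$. This set is open, and its points in $\Sigma$ are interior to each half-space that contains $y$ but not $x$. For $w\ne1$, the sets $V(w,1)$ and $V(1,w)$ contain the two ends of a line through both centers. So some $g$ takes $\overline\Sigma\setminus V(w,1)$ into $V(1,w)$. The former set contains a half-space $D$, and then $gD\subset\Cone(w)$.

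2. Let $H$ be the crossing wall, and suppose that $P$ contains no $r$-ball. Each $W_1$-orbit meets $P$, in any of its points nearest to a fixed chamber of $P$. So every $r$-ball in $W$ is cut by some wall $uH_i$.

Let $\mathcal H$ be the finite set consisting of $H$ and the walls that cut $N_r(1)$. Choose $w$ separated from $1$ by as many members of $\mathcal H$ as possible. Then $\Cone(w)$ lies on one side of each member. By part 1, so does some half-space $D$. Let $t$ be the reflection in the wall of $D$. Each wall cutting $N_r(1)$ has a side disjoint from $D$, so each wall cutting $N_r(t)$ has a side contained in $D$. Such a wall cannot cross $H$, which is a contradiction.

3. Let $P=D_1\cap D_2$, with walls $H_1,H_2$. If $D_1^c\cap D_2^c$ contains a chamber, translate that chamber to $1$. Then $P$ contains a cone, so it is deep. In particular, the four quadrants of a pair of crossing walls are deep.

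Now suppose that $D_1^c\subset D_2$ and that $P$ is not deep. If a wall crosses $H_1$ but not $H_2$, then one of its sides misses $D_2^c$. That side meets $D_1$ in a quadrant contained in $P$, which is impossible. By symmetry, $H_1$ and $H_2$ are crossed by the same walls. This set of walls is invariant under both reflections, and it is nonempty since $n\ge2$. Part 2 now gives a contradiction.
\end{proof}

For $P\subset W$ put $P^{(r)}=\{x\mid N_r(x)\subset P\}$. Part 3 has two consequences which we will use repeatedly.
\begin{description}
\item[(D1)] Distinct half-spaces are at infinite Hausdorff distance.
\item[(D2)] If a convex set contains $D^{(r)}$ for a half-space $D$, then it contains $D$.
\end{description}

\subsection{Monotone functions}

Fix the parameters $q_\sigma$, and write $p=p(\Delta)$. Since $W$ has exponential growth and $q_w\ge2^{\ell(w)}$, we have $1<p<\infty$. From now on $s$ ranges over $(p,p+1]$, and the letters $c,C$ in estimates denote positive constants independent of $s$. Put $\omega(w)=q_w^{1-s}$. An \emph{edge} is a pair $(w,\sigma)$ with $w<w\sigma$.

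\begin{proposition}\label{Monotone}
For each $v$, $\sum_{u\in\Cone(v)}\omega(u)\ge c\,\omega(v)Z(s)$. If $\nu\from W\to[0,\infty)$ is nondecreasing for $\le$, then
$$Z(s)\sum_{\text{\rm edges }(w,\sigma)}\bigl(\nu(w\sigma)-\nu(w)\bigr)\,\omega(w)\ \le\ C\sum_{u\in W}\nu(u)\,\omega(u).$$
\end{proposition}

\begin{proof}
Choose a half-space in each of the finitely many sets $v^{-1}\Cone(v)$. Translating by $v$ gives half-spaces $D(v)\subset\Cone(v)$ with $d(v,D(v))\le r$, for a constant $r$. If $D$ is one of the chosen half-spaces and $t$ is its reflection, then $W=D\sqcup tD$ and $\omega(tu)\le C\omega(u)$. So $D$ has weight at least $cZ(s)$. Since $\omega$ is multiplicative on reduced products,
\begin{equation}\label{Weight}
\sum_{u\in D(v)}\omega(u)\ge c\,\omega(v)Z(s).
\end{equation}
This proves the first assertion.

A given half-space equals $D(v)$ for boundedly many $v$. Indeed, suppose that $D(v)=D(v_1)$, and take $g$ in it with $d(v,g)\le r$. Then $\ell(v_1)\le\ell(g)\le\ell(v)+r$, and by symmetry $\ell(v)\le\ell(v_1)+r$. So $d(v_1,g)=\ell(g)-\ell(v_1)\le2r$.

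Fix $u$, and let $\mathcal E(u)$ be the set of edges $(w,\sigma)$ with $u\in D(w\sigma)$. These half-spaces contain $u$ and not $1$, so any two are nested or have crossing walls. By Dilworth's theorem they form boundedly many chains $D_1\supsetneq D_2\supsetneq\cdots$. If $j\ge i+r+1$, then $N_{r+1}(D_j)\subset D_i$. So for edges $(w_i,\sigma_i)$, $(w_j,\sigma_j)$ with these half-spaces we have $w_j\in D_i$, and hence $w_i\sigma_i\le w_j$.

Thus $\mathcal E(u)$ splits into boundedly many sets, each lying along one minimal gallery from $1$ to $u$. Therefore
$$\sum_{(w,\sigma)\in\mathcal E(u)}\bigl(\nu(w\sigma)-\nu(w)\bigr)\le C\nu(u).$$
Multiply by $\omega(u)$, sum over $u$, and apply \eqref{Weight}.
\end{proof}

\begin{corollary}\label{Pole}
$c/(s-p)\le Z(s)\le C/(s-p)$.
\end{corollary}

\begin{proof}
The sums $S_k(s)=\sum_{\ell(w)=k}q_w^{1-s}$ are submultiplicative in $k$. If some $S_k(p)$ were less than $1$, then $Z$ would converge slightly below $p$. So $S_k(s)\ge(\max q_\sigma)^{-k(s-p)}$ for all $k$, which gives the lower bound.

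Proposition~\ref{Monotone} with $\nu=\ell$ gives $Z^2\le C\sum\ell(u)\omega(u)\le-C\,dZ/ds$. So the derivative of $1/Z$ is at least $1/C$, which gives the upper bound.
\end{proof}

\section{Random apartments}

\subsection{The random apartment through a chamber}

Fix $o\in\Delta$. For a finite convex set $E\subset W$ containing $1$, let $I(E)$ be the set of isometries $E\to\Delta$ taking $1$ to $o$. Suppose that $w\in E$ and $w\sigma\notin E$, and let $E^+$ be the convex hull of $E\cup\{w\sigma\}$, which is finite. By (B1)--(B3), the restriction map $I(E^+)\to I(E)$ is exactly $q_\sigma$-to-one. Any larger finite convex set is reached by such steps. So the uniform measures on the sets $I(E)$ are compatible, and they define a random apartment $A$ containing $o$. It has two properties.

\begin{description}
\item[(P1)] $\Prob(x\in A)=a(x)$, where $a(x)=1/q_{\delta(o,x)}$. Hence $\sum_xa(x)^s=Z(s)$.
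\item[(P2)] If an apartment $A_0$ contains $o$ and $x$, then $A$ agrees with $A_0$ on $N_r(x)$ with probability at least $c_r\,a(x)$.
\end{description}

For (P1), take $E$ to be the hull of $\{1,w\}$. Then $I(E)$ is in bijection with the $q_w$ chambers at Weyl distance $w$ from $o$. For (P2), the hull of $\{1\}\cup N_r(w)$ is reached from this $E$ in at most $|N_r(w)|$ steps.

\subsection{Singular panels}

Let $f\from\Delta\to\Delta'$ be a coarse embedding between admissible buildings of equal dimension, with $T$ and $R$ as in Proposition~\ref{Supports}. Choose chambers $o,o'$ and orient the buildings from them. Constants may now depend on $f,o,o'$. For $y\in\Delta'$ define
$$\mu(y)=\Prob(y\in TA),\qquad b(y)=1/q'_{\delta(o',y)},\qquad \hat a(y)=\max\{a(x)\mid d(fx,y)\le R+1\},$$
where the maximum of the empty set is $0$. The sets $f^{-1}N_{R+1}(y)$ have bounded diameter, and $a$ changes by a bounded factor over a bounded distance. Therefore
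\begin{equation}\label{Upper}
\mu\le C\hat a,\qquad\sum_y\hat a(y)^s\le CZ(s).
\end{equation}

Consider a panel $\pi$ of $\Delta'$. The set $TA\cap\pi$ depends only on $A\cap f^{-1}N_{R+1}(\pi^-)$. So (P2) gives, for every apartment $A_0$ containing $o$,
\begin{equation}\label{Lower}
TA_0\cap\pi\ne\emptyset\quad\Longrightarrow\quad\Prob(TA\cap\pi=TA_0\cap\pi)\ge c\,\hat a(\pi^-)>0.
\end{equation}

Call $\pi$ a \emph{fold} if, for some apartment $A_0$ containing $o$, the cycle $TA_0$ is not unfolded at $\pi$. Call $\pi$ a \emph{gap} if $\mu(\pi^-)>0$ but $\mu$ vanishes somewhere on $\pi$. Folds and gaps are the \emph{singular} panels.

For a cycle $z$, the number $|z\cap\pi\setminus\{\pi^-\}|-|z\cap\{\pi^-\}|$ is nonnegative, by parity. It is zero exactly when $z$ is unfolded at $\pi$. Taking expectations and using \eqref{Lower}, we get
\begin{equation}\label{Flow}
\sum_{y\in\pi\setminus\{\pi^-\}}\mu(y)-\mu(\pi^-)\ \ge\
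\begin{cases}c\,\hat a(\pi^-)&\text{if $\pi$ is a fold,}\\0&\text{always.}\end{cases}
\end{equation}
Let $(w,\sigma)$ be an edge of $W'$, and consider the $\sigma$-panels $\pi$ with $\delta(o',\pi^-)=w$. The chambers at Weyl distance $w$ from $o'$ are their selected chambers, and the chambers at Weyl distance $w\sigma$ are all their other chambers. So the function
$$\kappa(w)=\sum_{\delta(o',y)=w}\mu(y)$$
is nondecreasing, and it is constant only if there are no folds.

\begin{proposition}\label{Finite}
We have $p(\Delta')\le p(\Delta)$. If both are equal to $p$, then
$$\sum_{\pi\text{\rm\ singular}}\hat a(\pi^-)^p<\infty.$$
\end{proposition}

\begin{proof}
Put $\nu(w)=(q'_w)^{s-1}\sum_{\delta(o',y)=w}\mu(y)^s$. For a panel $\pi$ with $q+1$ chambers put
$$\gamma(\pi)=q^{s-1}\sum_{y\in\pi\setminus\{\pi^-\}}\mu(y)^s-\mu(\pi^-)^s.$$
For an edge $(w,\sigma)$, the quantity $(\nu(w\sigma)-\nu(w))(q'_w)^{1-s}$ is the sum of $\gamma$ over the panels just described.

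Let $m$ be the sum of $\mu$ over $\pi\setminus\{\pi^-\}$. By H\"older's inequality the first term of $\gamma(\pi)$ is at least $m^s$. At a gap one summand vanishes, so that term is at least $(q/(q-1))^{s-1}m^s$. By \eqref{Lower} and \eqref{Flow}, and since $s>p(\Delta)>1$, we have $\gamma(\pi)\ge0$ always, and $\gamma(\pi)\ge c\,\hat a(\pi^-)^s$ when $\pi$ is singular.

In particular $\nu$ is nondecreasing. By \eqref{Upper},
$$\mu(o')^sZ'(s)\le\sum_w\nu(w)(q'_w)^{1-s}=\sum_y\mu(y)^s\le CZ(s).$$
Since $T$ is injective, $o'$ can be chosen with $\mu(o')>0$. This proves $p(\Delta')\le p(\Delta)$.

Now suppose that the exponents agree, and let $o'$ be arbitrary. Proposition~\ref{Monotone} and Corollary~\ref{Pole} give $\sum_\pi\gamma(\pi)\le CZ(s)/Z'(s)\le C$. Let $s$ decrease to $p$.
\end{proof}

For the rest of this section assume $p(\Delta)=p(\Delta')=p$. Then $Z$ and $Z'$ are comparable, and tend to infinity as $s\downarrow p$. Call $Y\subset\Delta'$ \emph{negligible} if
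$$\sum_{y\in Y}\hat a(y)\,b(y)^{s-1}=o(Z(s))\qquad\text{as }s\downarrow p.$$
Changing $o,o'$ changes $\hat a,b$ by bounded factors, so it does not affect this notion. We record three facts.

\begin{description}
\item[(N1)] If $\sum_Y\hat a^p<\infty$ or $\sum_Yb^p<\infty$, then $Y$ is negligible. Indeed, H\"older's inequality bounds the sum by $CZ'(s)^{1-1/s}$ or by $CZ(s)^{1/s}$ respectively, and $p>1$.
\item[(N2)] Every bounded neighborhood of the union of the singular panels is negligible. Indeed, $\hat a\le C\hat a(\pi^-)$ near a singular panel $\pi$, so Proposition~\ref{Finite} and (N1) apply.
\item[(N3)] The set $\{\hat a>0\}$ is not negligible. Indeed, choose $o'$ with $\mu(o')>0$. Then $\sum\mu\,b^{s-1}=\sum\kappa(w)(q'_w)^{1-s}\ge\mu(o')Z'(s)$.
\end{description}

\subsection{Partners}

Say that $x\in\Delta$ is a \emph{partner} of $y\in\Delta'$ if
$$y\in Tz\iff x\in z\qquad\text{for every cycle }z,$$
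and $y$ is the only chamber related to $x$ in this way. This notion does not involve $o$ or $o'$. When $f$ is a quasi-isometry the uniqueness is automatic, because apartments separate chambers. In that case $x$ is a partner of $y$ for $f$ exactly when $y$ is a partner of $x$ for $\bar f$.

\begin{lemma}\label{Partner}
Let $x_k,y_k$ be chambers with $d(fx_k,y_k)\le R+1$. Pass to a subsequence so that there is a limit map $F$ as in Section~\ref{SectionLimits}, and so that $y_k\to y$. If $F$ is a bounded distance from an isomorphism $\phi$, then $Z=Z'$, and $y_k$ has a partner for all large $k$.
\end{lemma}

\begin{proof}
The isomorphism $\phi$ identifies the types and parameters, so $Z=Z'$. Also $T_Fz=\phi(z)$ for every cycle $z$. Let $\xi_k\in\Delta$ converge to $\phi^{-1}(y)$. If for infinitely many $k$ some cycle $z_k$ violated the equivalence $y_k\in Tz_k\iff\xi_k\in z_k$, then a limit $z$ of these cycles would violate $T_Fz=\phi(z)$.

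Suppose that for infinitely many $k$ the equivalence also holds for some $y_k^*\ne y_k$. Then every apartment containing $\xi_k$ meets $f^{-1}N_R(y_k^*)$. This set has bounded size, so by (P1), with base chamber $\xi_k$, it lies a bounded distance from $\xi_k$. We may therefore assume that $y_k^*\to y^*\ne y$. Choose an apartment containing $\phi^{-1}(y)$ but not $\phi^{-1}(y^*)$. By (B1) it is a limit of apartments $A_k$ of $\Delta$. For large $k$, $TA_k$ contains $y_k$ but not $y_k^*$, which is a contradiction.
\end{proof}

The next statement turns information about most chambers into information about all of them.

\begin{proposition}\label{Exact}
Suppose that $Z=Z'$, and that the chambers of $\Delta'$ with no partner form a negligible set. If $o$ is a partner of $o'$, then there are no folds, and $\mu>0$ everywhere.
\end{proposition}

\begin{proof}
We have $\kappa(1)=\mu(o')=1$, so $\kappa\ge1$. Let $P=\{\mu>0\}$. If $y$ has a partner $x$, then $\mu(y)=a(x)$, and different chambers $y$ have different partners. Apply H\"older's inequality to these chambers, and \eqref{Upper} to the rest:
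\begin{align*}
Z(s)\le\sum_w\kappa(w)(q'_w)^{1-s}&=\sum_{y\in P}\mu(y)\,b(y)^{s-1}\\
&\le Z(s)^{1/s}\Bigl(\sum_{y\in P}b(y)^s\Bigr)^{1-1/s}+o(Z(s))\ \le\ Z(s)+o(Z(s)).
\end{align*}
It follows that
$$\sum_w(\kappa(w)-1)(q'_w)^{1-s}=o(Z(s))\qquad\text{and}\qquad\sum_{y\notin P}b(y)^s=o(Z(s)).$$

By Proposition~\ref{Monotone}, each cone carries a definite fraction of $Z(s)$. Since $\kappa$ is nondecreasing, the first estimate forces $\kappa\equiv1$. So there are no folds. In particular, if $P$ meets a panel $\pi$, then it contains $\pi^-$.

Suppose that $y_0\notin P$, and let $v=\delta(o',y_0)$. Then $P$ omits every chamber reached from $o'$ by a minimal gallery through $y_0$. For each $u\in\Cone(v)$ there are $q'_u/q'_v$ such chambers at Weyl distance $u$. Together they contribute at least $cZ(s)$ to the second sum, which is a contradiction.
\end{proof}

\subsection{Proof of Theorems~\ref{Main} and~\ref{Quant}}

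\paragraph{Step 1: Quasi-isometries.} Let $f$ be a quasi-isometry. Proposition~\ref{Finite}, applied to $f$ and to $\bar f$, shows that the exponents agree. Fix any $o,o'$. Let $Y_r$ consist of the chambers $y$ such that $y$ is within $r$ of a singular panel for $f$, or $\bar fy$ is within $r$ of a singular panel for $\bar f$. The first kind form a negligible set by (N2). The sum of $b^p$ over the second kind is finite, by Proposition~\ref{Finite} for $\bar f$. So $Y_r$ is negligible, by (N1).

By (N3) there are sequences $y_k\notin Y_k$ with $\hat a(y_k)>0$. Take any such sequence, and form a limit map $F$ as in Lemma~\ref{Partner}. By Lemma~\ref{Limit}, an unfolded apartment of $\Delta_\infty$ is a limit of apartments $A_k$ containing $o$. Each $TA_k$ is unfolded at all panels within $k$ of $y_k$. So $T_F$ takes unfolded apartments to unfolded cycles, and similarly so does $T_F^{-1}$. By Theorem~\ref{Unfolded}, $F$ is a bounded distance from an isomorphism.

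Lemma~\ref{Partner} now gives $Z=Z'$. Since the sequence was arbitrary, it also gives an $r$ such that every chamber in $\{\hat a>0\}\setminus Y_r$ has a partner. Thus partners exist, and the chambers without one form a negligible set. The same holds for $\bar f$.

Now choose $o,o'$ to be partners. By Proposition~\ref{Exact}, neither $f$ nor $\bar f$ has a fold. So Theorem~\ref{Unfolded} applies to $f$ itself. This proves Theorem~\ref{Quant} and part 1 of Theorem~\ref{Main}.

\paragraph{Step 2: Coarse embeddings.} The inequality in part 2 was proved in Proposition~\ref{Finite}, and isomorphic buildings have equal exponents. Suppose that the exponents are equal, and let $P=\{\mu>0\}$.

The set $P$ is within Hausdorff distance $R$ of $f(\Delta)$, because every chamber of $\Delta$ lies in an apartment containing $o$. If a nonsingular panel $\pi$ meets $P$, then $\pi^-\in P$ since $\pi$ is not a fold. Then $\pi\subset P$ since $\pi$ is not a gap.

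By (N2) and (N3) there are sequences $y_k$ with $\hat a(y_k)>0$ whose distance from the singular panels tends to infinity. For any such sequence, $P$ contains larger and larger balls about $y_k$. So the limit map $F$ is coarsely onto, which makes it a quasi-isometry. The limit buildings are admissible, so by Step 1, $F$ is a bounded distance from an isomorphism.

As before, Lemma~\ref{Partner} shows that $Z=Z'$, that partners exist, and that the chambers without one form a negligible set. Choose $o,o'$ to be partners. Proposition~\ref{Exact} gives $P=\Delta'$. So $f$ is coarsely onto, and Step 1 applies to $f$. \qed

\section{Quasi-isometries that do not fold}\label{SectionUnfolded}

It remains to prove Theorem~\ref{Unfolded}. We reduce it to a statement about a single apartment.

\begin{proposition}\label{Walls}
Let $g\from W\to W'$ be a quasi-isometry between admissible Coxeter groups of equal dimension. Let $\Phi$ be a bijection between their sets of half-spaces, commuting with complements, such that $g(D)$ is within Hausdorff distance $r$ of $\Phi D$ for all $D$. Then there is an isomorphism of Coxeter complexes $\phi$ with $\phi(D)=\Phi D$ for all $D$. Its distance from $g$ is bounded in terms of $r$ and $W'$.
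\end{proposition}

\subsection{Proof of Theorem~\ref{Unfolded}}

\paragraph{Step 1: Apartments go to apartments.} Let $z$ be an unfolded cycle. Let $\sigma\in S$ act on $z$ by exchanging the two chambers of $z$ in each $\sigma$-panel that it meets. We check the Coxeter relations. Suppose that $\sigma\tau$ has finite order $m$. An orbit of $\sigma$ and $\tau$ lies in a finite residue of rank 2, and it contains $\pi^-$ for each panel $\pi$ of the residue that it meets. So its chamber nearest to the chamber $c_0$ of (O3) is $c_0$ itself. At each step along the orbit, $\delta(c_0,\cdot)$ is multiplied by the generator used. So the orbit closes up after $2m$ steps.

Thus $W$ acts on $z$. Galleries of reduced type compute Weyl distance, so the orbit maps are isometries. Hence an unfolded cycle is a disjoint union of unfolded apartments.

Let $A$ be an unfolded apartment of $\Delta$, and let $A'$ be one of the apartments making up $TA$. Then $T^{-1}A'$ is nonempty and lies in a bounded neighborhood of $A$. By Lemma~\ref{Near}, $TA=A'$. So $A\mapsto A'=TA$ is a bijection between the unfolded apartments of the two buildings.

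If two apartments share the $r$-ball about $x$ of one of them, then they agree on $N_r(x)$. Proposition~\ref{Supports} gives:
\begin{description}
\item[$(*)$] For each $r$ there is $r'$ such that if unfolded apartments $A,B$ agree on $N_{r'}(x)$, then $A',B'$ agree on $N_r(fx)$. The same holds for $\bar f$.
\end{description}

\paragraph{Step 2: Chains of switches.} Let $A,B$ be unfolded apartments in either building, with a common chamber $x$. We claim that there is a sequence of unfolded apartments $A=B_0,B_1,\dots$, all containing $A\cap B$ and each a switch of the previous one, which ends at $B$ or converges to $B$.

Given $B_i\ne B$, let $y\in B\setminus B_i$ be nearest to $x$. It shares a panel $\pi$ with a chamber $y_0\in B_i\cap B$. This is the only chamber of $\pi$ common to both apartments, so $y_0=\pi^-$. By (B2), $B_i\cap B$ lies in the half-space $D$ of $B_i$ with $D\cap\pi=\{y_0\}$. By (O2) there is an unfolded apartment $B_{i+1}\supset D\cup\{y\}$, and it is a switch of $B_i$ by \eqref{Switch}. The sets $B_i\cap B$ increase and exhaust $B$. This proves the claim.

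\paragraph{Step 3: Switches go to switches.} Suppose that $A,B\subset\Delta$ are unfolded apartments and $A\cap B=D$ is a half-space. Since $D$ is deep, $(*)$ shows that $E=A'\cap B'$ is nonempty. Join $A'$ to $B'$ by a chain $B_i'$ as in Step 2, and put $B_i=T^{-1}B_i'$. This sequence starts at $A$, and ends at or converges to $B$.

Let $x\in D^{(r)}$ with $r$ large. Then $A',B'$ agree on a large ball about $fx$. So does $B_i'$, because it contains $E$. By $(*)$, $x\in B_i$. So $B_i\supset D$ for all $i$, by (D2).

Let $\pi$ be a panel on the wall of $D$. Since $A\cap\pi\ne B\cap\pi$, there is an $i$ with $B_i\cap\pi\ne B_{i+1}\cap\pi$. By \eqref{Switch}, $B_i\cap B_{i+1}=D$. On the other side, $D'=B_i'\cap B_{i+1}'$ is a half-space containing $E$.

Let $y\in D'^{(r)}$ with $r$ large. By $(*)$, $B_i$ and $B_{i+1}$ agree on a large ball about $\bar fy$, so on that ball they coincide with $D$. Hence $A,B,B_i$ all agree on a large ball about $\bar fy$. Applying $(*)$ again gives $y\in A'\cap B'=E$. By (D2), $E=D'$. So $B'$ is a switch of $A'$. The same argument applies to $T^{-1}$.

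\paragraph{Step 4: An isomorphism on each apartment.} Let $A$ be an unfolded apartment, and let $g\from A\to A'$ be a map within $R$ of $f$. By (O2), each wall of $A$ bounds a half-space $D=A\cap B$ with $B$ unfolded. Put $\Phi D=A'\cap B'$ and $\Phi(D^c)=(\Phi D)^c$.

By $(*)$ there is a uniform $r$ with $g(D^{(r)})\subset\Phi D$ and $g^{-1}((\Phi D)^{(r)})\subset D$. Every half-space $D$ lies in a uniform neighborhood of $D^{(r)}$, since half-spaces are deep and $W$ has finitely many orbits of panels. So $g(D)$ and $g(D^c)$ lie in uniform neighborhoods of $\Phi D$ and of its complement. The corresponding inclusions for $\bar f$ make these into uniform bounds on Hausdorff distance. By (D1), $\Phi$ is well defined, and the same construction for $\bar f$ gives its inverse.

Proposition~\ref{Walls} provides an isomorphism $\phi_A\from A\to A'$ within a uniform distance $R_1$ of $f$.

\paragraph{Step 5: Gluing.} Suppose that unfolded apartments $A,B$ agree on a large ball about $x\in A$. Let $\iota\from A\to B$ and $\iota'\from A'\to B'$ be the isometries that fix the intersections. By $(*)$, the automorphism $\psi=\phi_A^{-1}\iota'^{-1}\phi_B\,\iota$ of $A$ moves each chamber of a large ball about $x$ by at most $2R_1$. Only finitely many automorphisms of $A$ move $x$ so little, and by (D1) each nontrivial one has unbounded displacement. So $\psi=1$ if the ball is large enough, that is,
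$$\phi_B\,\iota=\iota'\phi_A.$$

In particular $\phi_A(x)=\phi_B(x)$, and the two maps induce the same bijection $S\to S'$. If $B$ is a switch of $A$, then $A\cap B$ contains large balls and $\phi_A(A\cap B)=A'\cap B'$. So in that case the maps agree on all of $A\cap B$.

Now let $A,B$ be any unfolded apartments containing $x$, and take a chain $B_i$ as in Step 2. The chamber $\phi_{B_i}(x)$ is independent of $i$, and it eventually equals $\phi_B(x)$. The same goes for the bijection of types. So by (O1) the maps $\phi_A$ assemble into a map $\phi\from\Delta\to\Delta'$ within $R_1$ of $f$.

Each chamber of a panel $\pi$ lies in an unfolded apartment together with $\pi^-$. Hence the bijection $\theta\from S\to S'$ is the same for all $A$, and $\phi$ takes $\sigma$-panels into $\theta(\sigma)$-panels. The same construction for $\bar f$ gives an inverse with the same property. So $\phi$ is an isomorphism. \qed

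\subsection{Proof of Proposition~\ref{Walls}}

The hypotheses are symmetric in $\Phi$ and $\Phi^{-1}$, up to changing $r$. A chamber far from $D^c$ is sent far from $(\Phi D)^c$. So a finite intersection of half-spaces is deep if and only if the intersection of their images is deep. By Lemma~\ref{Deep}(3), two half-spaces meet if and only if their images do. In particular, $\Phi$ preserves crossing of walls.

\paragraph{Step 1: Concurrent walls.} Call walls \emph{concurrent} if their reflections lie in one finite parabolic subgroup of rank 2. We claim that if three half-spaces $D_1,D_2,D_3$ have concurrent walls and empty intersection, then $P=\bigcap\Phi D_i$ is empty. Since $P$ is not deep, it suffices to show that $P$ is deep if it is nonempty.

\subparagraph{The case $n\ge3$.} The three reflections lie in a finite parabolic subgroup $G$ of rank $n-1$. Consider the fixed set of $G$ in $\Sigma$, with its cellulation by Coxeter polytopes. It consists of one diameter in each $G$-invariant $n$-cell, joining the centers of two $(n-1)$-faces. Each such face lies in exactly two $n$-cells, and both are $G$-invariant. So the fixed set is a convex $1$-manifold without boundary, that is, a geodesic line.

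Let $\Lambda$ be the set of chambers that meet this line. Some wall $H$ strictly separates two points of the line. By convexity, $\Lambda$ goes arbitrarily far into both sides of $H$. Then $g(\Lambda)$ goes arbitrarily far into both sides of $\Phi H$, and it stays a bounded distance from the wall $H_i'$ of each $\Phi D_i$.

The reflections in the $H_i'$ have bounded displacement on $g(\Lambda)$. By the triangle inequality, so does each element $u$ of the group that they generate. So $g(\Lambda)$ stays a bounded distance from each wall $uH_i'$, and that wall must therefore cross $\Phi H$. Now apply Lemma~\ref{Deep}(2).

\subparagraph{The case $n=2$.} Now $W,W'$ are generated by the reflections in the sides of compact polygons in $\hyp^2$. The map $g$ induces a homeomorphism $h$ of the circles at infinity, which takes the endpoints of each wall to those of its image. Distinct walls have distinct endpoints.

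Fix a wall $H$ with reflection $t$. On one side of $H$, list the endpoints of the walls crossing $H$ in order as $(u_i)_{i\in\mathbf Z}$, and put $v_i=tu_i$. The wall with endpoint $u_i$ has its other endpoint at some $v_{j(i)}$. Symmetry under $t$ shows that $j$ is an involution. Symmetry under a translation along $H$ shows that $j(i)-i$ is bounded.

Let $t'$ be the reflection in $\Phi H$, and put $u_i'=h(u_i)$ and $v_i'=t'u_i'$. Since $h$ respects the order along each arc, $h(v_i)=v'_{i+k}$ for a constant $k$. So $i\mapsto j(i)+k$ is also an involution, which gives $j(i+k)=j(i)-k$ for all $i$. As $j(i)-i$ is bounded, $k=0$. Thus $\Phi(tH_1)=t'\,\Phi H_1$ for every wall $H_1$ that crosses $H$.

All the walls through a vertex are obtained from two adjacent ones by repeated reflection. So their images pass through a common point. If $P$ is nonempty it is then a sector, which is deep.

\paragraph{Step 2: Chambers go to chambers.} For a positive root $\alpha$ of $W'$, let $D_\alpha$ be the corresponding half-space containing $1$. A set of positive roots is \emph{closed} if it contains every root that is a positive combination of two of its members. We use the following fact \cite[Lemma 4.1]{Dyer}: if a finite set of positive roots is closed and has closed complement, then it equals $\{\alpha\mid w\notin D_\alpha\}$ for a unique $w$.

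Fix $x\in W$, and translate so that $g(x)=1$. Put
$$\mathcal O=\{\Phi D\mid x\in D\},\qquad I=\{\alpha>0\mid D_\alpha\notin\mathcal O\}.$$
If $\alpha\in I$ then $D_\alpha^c$ meets $N_r(1)$, so $|I|$ is uniformly bounded.

Suppose that $I$ or its complement is not closed. Then for some root $\gamma$ that is a positive combination of roots $\alpha,\beta$, the set $\mathcal O$ contains one of the triples $D_\alpha^c,D_\beta^c,D_\gamma$ or $D_\alpha,D_\beta,D_\gamma^c$. Either triple has empty intersection. Its members meet pairwise, because their preimages all contain $x$. In particular no two of them are nested.

If no two of the three walls crossed, then the complements of the three half-spaces would be pairwise disjoint. A chamber of the first half-space adjacent to its wall would then lie in all three. So two of the walls cross. As the three roots are coplanar, the walls are concurrent. Step 1, applied to $\Phi^{-1}$, says that the preimages have empty intersection, which is a contradiction.

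So there is a unique chamber $\phi(x)$ lying in every member of $\mathcal O$, and its distance from $g(x)$ is $|I|$. By symmetry $\phi$ is a bijection, and $\phi(D)=\Phi D$ for all $D$. It preserves the number of separating walls, so it preserves $d$.

\paragraph{Step 3: Types.} Define $\theta_x\from S\to S'$ by $\phi(x\sigma)=\phi(x)\theta_x(\sigma)$. A set $J\subset S$ generates a finite group if and only if the half-spaces containing $x\sigma$ but not $x$, for $\sigma\in J$, have a common chamber. In that case the residue $xW_J$ is the union of the minimal galleries from $x$ to the nearest such chamber. So $\theta_x$ is an isomorphism of nerves, and $\phi$ takes finite residues to finite residues.

Looking at residues of rank 2, we see that $\theta_x$ preserves the Coxeter matrix, and that $\theta_{x\sigma}=\theta_x$ on every edge of $L$ containing $\sigma$. So these two maps agree on an $(n-1)$-simplex. Since $L$ is a gallery connected pseudomanifold, they agree everywhere. Therefore $\theta_x$ is independent of $x$, and $\phi$ is an isomorphism of Coxeter complexes. \qed

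\begin{thebibliography}{99}

\bibitem{AB} P. Abramenko and K. S. Brown, \emph{Buildings: Theory and Applications}, Graduate Texts in Math. 248, Springer, 2008.

\bibitem{BX} J. Bounds and X. Xie, \emph{Quasi-isometric rigidity of a class of right-angled Coxeter groups}, arXiv:1804.03123.

\bibitem{Bourdon} M. Bourdon, \emph{Cohomologie $\ell_p$ en degr\'es sup\'erieurs et dimension conforme}, Ann. Inst. Fourier 66 (2016).

\bibitem{BP} M. Bourdon and H. Pajot, \emph{Rigidity of quasi-isometries for some hyperbolic buildings}, Comment. Math. Helv. 75 (2000), 701--736.

\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric Spaces of Non-positive Curvature}, Springer, 1999.

\bibitem{BrinkHowlett} B. Brink and R. B. Howlett, \emph{A finiteness property and an automatic structure for Coxeter groups}, Math. Ann. 296 (1993).

\bibitem{CF} P.-E. Caprace and K. Fujiwara, \emph{Rank one isometries of buildings and quasi-morphisms of Kac--Moody groups}, Geom. Funct. Anal. 19 (2010); arXiv:0809.0470.

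\bibitem{CR} P.-E. Caprace and B. R\'emy, \emph{Simplicity and superrigidity of twin building lattices}, Invent. Math. 176 (2009).

\bibitem{Clais} A. Clais, \emph{Combinatorial modulus on boundary of right-angled hyperbolic buildings}, arXiv:1411.3562.

\bibitem{Davis} M. W. Davis, \emph{The Geometry and Topology of Coxeter Groups}, Princeton Univ. Press, 2008.

\bibitem{Dyer} M. Dyer, \emph{On the weak order of Coxeter groups}, Canad. J. Math. 71 (2019).

\bibitem{Dymara} J. Dymara, \emph{Thin buildings}, Geom. Topol. 10 (2006).

\bibitem{FHT} B. Farb, C. Hruska and A. Thomas, \emph{Problems on automorphism groups of nonpositively curved polyhedral complexes and their lattices}, in Geometry, Rigidity, and Group Actions, Univ. Chicago Press, 2011.

\bibitem{Genevois} A. Genevois, \emph{Quasi-isometrically rigid subgroups in right-angled Coxeter groups}, arXiv:1909.04318.

\bibitem{HMT} D. Hume, J. M. Mackay and R. Tessera, \emph{Poincar\'e profiles of groups}, Rev. Mat. Iberoam. 36 (2020).

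\bibitem{KL} B. Kleiner and B. Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES 86 (1997), 115--197.

\bibitem{LN} A. L\'opez Neumann, \emph{Top degree $\ell^p$-homology and conformal dimension of buildings}, arXiv:2204.05808.

\bibitem{Mosher} L. Mosher, \emph{Homology and dynamics in quasi-isometric rigidity of once-punctured mapping class groups}, lecture notes, LMS Durham Symposium, arXiv, 2003.

\bibitem{NR} G. A. Niblo and L. D. Reeves, \emph{Coxeter groups act on CAT(0) cube complexes}, J. Group Theory 6 (2003).

\bibitem{Xie} X. Xie, \emph{Quasi-isometric rigidity of Fuchsian buildings}, Topology 45 (2006).

\end{thebibliography}

\end{document}
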